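\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\nrm}[1]{\Vert#1\Vert}
\newcommand{\brk}[1]{\langle#1\rangle}
\newcommand{\rd}{\partial}
\newcommand{\nb}{\nabla}
\newcommand{\bbT}{\mathbb T}
\newcommand{\bbR}{\mathbb R}
\newcommand{\calB}{\mathcal B}
\newcommand{\calQ}{\mathcal Q}
\newcommand{\calT}{\mathcal T}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title{The zeroth law of turbulence for long-time averages\\ on the 3D torus with a viscosity-independent force}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a single time-periodic force on $\bbT^3$ for which the Navier-Stokes equations have, along a sequence of vanishing viscosities, time-periodic solutions with bounded energy and non-vanishing mean dissipation. For any $\alpha<1$, the force can be taken arbitrarily close in $C^\alpha$ to the Kolmogorov force.
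\end{abstract}

\section{Introduction}

Kolmogorov's theory \cite{K41} assumes that a continually stirred fluid keeps dissipating energy at a positive rate as its viscosity tends to zero. This assumption is known as the zeroth law. To state it, consider on $\bbT^3=(\bbR/2\pi\mathbb Z)^3$ the equations
\begin{equation}\label{NS}
\rd_tu+u\cdot\nb u+\nb p=\nu\Delta u+f,\qquad \nb\cdot u=0 .
\end{equation}
We normalize the volume of the torus to one and write
\[
\brk{F}=\liminf_{T\to\infty}\frac1T\int_0^T\!\!\int F\,dx\,dt .
\]
A classical solution with bounded energy satisfies $\nu\brk{|\nb u|^2}=\brk{f\cdot u}$. The problem is to find one force $f$, viscosities $\nu_n\to0$ and corresponding solutions $u_n$ such that
\begin{equation}\label{law}
\sup_n\sup_t\nrm{u_n(t)}_{L^2}<\infty,\qquad \liminf_{n\to\infty}\nu_n\brk{|\nb u_n|^2}>0 .
\end{equation}

There are two trivial versions of this problem. If the energy is not required to be bounded, the shear flow $\nu^{-1}\sin x_1\,e_3$ is an example. If the force may depend arbitrarily on $\nu$, one can force directly at wave number $\nu^{-1/2}$. For a fixed periodic force in $L^2$, on the other hand, periodic solutions of the linear Stokes equations never satisfy \eqref{law}: a weak limit solves $\rd_tu+\nb p=f$, and $f$ does no mean work on it. Thus \eqref{law} requires a nonlinear cascade which operates for all time.

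Jeong and Yoneda \cite{JY} proposed $2+\frac12$-dimensional vortex stretching as the mechanism, and proved enhanced dissipation on a short time interval. In this paper we use the same class of flows to prove \eqref{law}.

\subsection{The $2+\frac12$-dimensional flow}

Let $u=(v,\theta)$ and $f=(g,h)$ be independent of $x_3$, where $v$ and $g$ are the horizontal components. Then \eqref{NS} becomes the following system on $\bbT^2$:
\begin{gather}
\rd_tv+v\cdot\nb v+\nb p=\nu\Delta v+g,\qquad\nb\cdot v=0,\label{planar}\\
\rd_t\theta+v\cdot\nb\theta=\nu\Delta\theta+h.\label{scalar}
\end{gather}
The horizontal vorticity is $\nb\theta$ rotated by a right angle, and it is stretched by $v$.

Our horizontal fields are divergence-free and have zero mean. So we write $v=\nb^\perp\psi$ and $g=\nb^\perp G$, where $\nb^\perp=(-\rd_2,\rd_1)$ and $\psi,G$ have zero mean. For a symmetric tensor $R$ set
\[
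\calT R=\Delta^{-1}\rd_i^\perp\rd_jR_{ij},\qquad \calQ(\psi)=\calT(\nb^\perp\psi\otimes\nb^\perp\psi).
\]
The operator $\calT$ is a Fourier multiplier of order zero which annihilates constants. Equation \eqref{planar} is equivalent to
\begin{equation}\label{stream}
\rd_t\psi+\calQ(\psi)=\nu\Delta\psi+G .
\end{equation}

\subsection{Main results}

The vertical force $h$, which supplies the energy, will be an arbitrary steady smooth function. The horizontal force $g$ consists of short pulses. Some of them drive shear flows, which mix $\theta$. The others remove the error which viscosity leaves behind after each shear.

\begin{theorem}[Zeroth law with a fixed force]\label{thm:main}
Let $0<\alpha<1$. There exist viscosities $\nu_n\to0$, a constant $C$, and a divergence-free, mean-zero field $g\in C^\alpha(\bbR\times\bbT^2;\bbR^2)$ of period $1$ in time, such that the following holds. For every mean-zero $h\in C^\infty(\bbT^2)$, the equations \eqref{NS} with $\nu=\nu_n$ and $f=(g,h)$ have a classical solution $u_n=(v_n,\theta_n)$ of period $1$ in time with
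\begin{equation}\label{main}
\sup_t\nrm{u_n(t)}_{L^2}\le C+2\nrm{h}_{L^2},\qquad
\liminf_{n\to\infty}\nu_n\brk{|\nb u_n|^2}\ge\tfrac13\nrm{h}_{L^2}^2 .
\end{equation}
The horizontal force does no work in the limit: $\brk{g\cdot v_n}\to0$.

There is also a field $\tilde g$, not necessarily periodic, with finite norm in $C^\alpha([0,\infty)\times\bbT^2)$, such that \eqref{main} holds for the solutions with force $(\tilde g,h)$ and zero initial velocity. These solutions are classical, and hence unique among Leray-Hopf solutions.
\end{theorem}

We deduce this from a statement about planar flows. Put $\delta=1/100$.

\begin{theorem}[Dissipation time independent of the viscosity]\label{thm:planar}
Let $0<\alpha<1$. There exist $\nu_n$ and $g$ as above, and classical solutions $v_n$ of \eqref{planar} with $\nu=\nu_n$, of period $1$ in time, with the following properties.
\begin{enumerate}
\item The $v_n$ converge uniformly to a bounded field $B$ which vanishes for $t\in[\delta,1]$ modulo $1$, and $\brk{g\cdot B}=0$.
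\item For every $n$ and every integer $l$, every mean-zero solution of $\rd_t\theta+v_n\cdot\nb\theta=\nu_n\Delta\theta$ satisfies
\begin{equation}\label{contraction}
\nrm{\theta(l+\delta)}_{L^2}\le\delta\nrm{\theta(l)}_{L^2}.
\end{equation}
\end{enumerate}
The same conclusions hold on $t\ge0$ for a force $\tilde g$ as above and the solutions with $v_n(0)=0$.
\end{theorem}

\begin{remark}
For $L\ge1$, the field $(L^{-1}v_n,L\theta_n)(t/L,x)$ solves \eqref{NS} with viscosity $\nu_n/L$ and force $(L^{-2}g(t/L,x),h)$. Hence every steady force $h(x_1,x_2)e_3$ with $h\ne0$ smooth and of zero mean is a $C^\alpha$ limit of forces for which \eqref{law} holds. This includes the Kolmogorov force $\sin x_1\,e_3$.
\end{remark}

\begin{remark}
By \eqref{contraction}, the long-time averages are unchanged if the initial vertical velocity is replaced by any other mean-zero function in $L^2(\bbT^2)$.
\end{remark}

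\subsection{Discussions}

\subsubsection{Recent theoretical developments and ideas of the proof}

Anomalous dissipation for passive scalars was obtained in \cite{DEIJ}, and developed further in \cite{CCS,AV,EL,HR}. Bru\`e and De Lellis \cite{BD} proved it for \eqref{NS} on a finite time interval, with forces $f^\nu$ bounded in $C^\alpha$. Later versions reach the Onsager exponent \cite{BCCDS,CP}, use steady forces \cite{JS}, or use other geometries \cite{L}. The closest result to ours is due to Cheskidov \cite{C}. He proved \eqref{law} for time-periodic solutions with forces $f^\nu$ converging in $C_tL^2_x$, and so showed that the scaling of the Doering-Foias upper bound \cite{DF} is attained.

In these constructions the force is computed from the solution and changes with $\nu$. Whether this can be avoided is Question 2.1 of \cite{BD}. Theorem \ref{thm:main} shows that it can, in $C^\alpha$ for any given $\alpha<1$, and for the long-time averages in terms of which the zeroth law is usually stated.

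The infinite time interval is the main difficulty. A force designed for the Euler equations leaves an error of order $\nu$ in each period. The flows which mix $\theta$ may amplify this error exponentially in time, while viscosity damps it only at rate $\nu$. So the error has to be removed, for infinitely many viscosities, by one and the same force. There are three ingredients.
\begin{itemize}
\item \emph{Forces which select a viscosity.} Let $W(x)$ oscillate at a high frequency $\kappa$, and apply the force $\chi'(t)W+\chi(t)^2W\cdot\nb W$ with $\int\chi\,dt=0$. An inviscid fluid responds with the wave $\chi W$, after which it is at rest and every particle is back in place. If $\nu\kappa^2$ is large, the wave is never excited, and the fluid feels only the averaged stress $\chi^2W\otimes W$. We choose this stress to cancel the error at viscosity $\nu_n$. The use of Reynolds stresses as controls goes back to \cite{S,AS,DS}. What we add is their use to separate viscosities.
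\item \emph{A simultaneous fixed point.} The corrections for different $n$ affect each other. We find them all at once by the Schauder-Tychonoff theorem.
\item \emph{A flow which dissipates every scalar.} Without this, the remnants of $\theta$ could accumulate over many periods. We place alternating shears in the gaps of a Cantor set of times. The idea of a recursive universal dissipator is due to Hess-Childs and Rowan \cite{HR}. We give a self-contained version which is compatible with the corrections.
\end{itemize}

\subsubsection{The energy flux}

Let $h\neq0$, let $u=u_n$ be the periodic solutions, and put $\varepsilon_n=\nu_n\brk{|\nb u|^2}$ and $\delta_ru=u(\cdot+r)-u$. Testing \eqref{NS} with $\varphi*u$ for a radial $\varphi$ gives the identity of \cite{DR},
\[
\frac14\int\nb\varphi(r)\cdot\brk{\delta_ru\,|\delta_ru|^2}\,dr=\brk{(\varphi*f)\cdot u}-\nu_n\brk{\nb u:\nb(\varphi*u)} .
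\]
Take $\varphi$ to be the normalized indicator of the ball of radius $\ell\le1$. By \eqref{main} and $f\in C^\alpha$, the right side is $\varepsilon_n+O(\ell^\alpha+\nu_n^{1/2}/\ell)$. Therefore
\[
\frac1{4\pi\ell}\int_{S^2}\brk{(\delta_{\ell e}u\cdot e)\,|\delta_{\ell e}u|^2}\,de=-\frac43\varepsilon_n+O\big(\ell^\alpha+\nu_n^{1/2}/\ell\big).
\]
This is Kolmogorov's four-thirds law, with a positive constant flux in the range $\nu_n^{1/2}\ll\ell\ll1$. Moreover, since $v_n$ converges uniformly, every weak limit of $u_n$ is a periodic weak solution of the forced Euler equations. It satisfies $\brk{f\cdot u}\ge\frac13\nrm{h}_{L^2}^2$, and so violates the energy balance.

\subsubsection{What is not proved}

Our force is neither smooth nor steady, and \eqref{law} is obtained along a sequence of viscosities. We make no claim of stability under horizontal or three-dimensional perturbations. In particular, the question raised in \cite{C} of whether the anomaly survives ensemble averaging is not settled here.

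\subsection{Organization of the paper}

After fixing notations, we define the shears in \ref{sec:shear} and the correcting waves in \ref{sec:wave}. In \ref{sec:inviscid} we compare the viscous and inviscid flows and construct $v_n$. In \ref{sec:scalar} we estimate the vertical velocity and prove the two theorems.

\subsection{Notations and parameters}

\subsubsection{Notations}

Fix $\alpha$ and put $\eta=(1-\alpha)/1000$. We write $A\lesssim A'$ if $A\le CA'$ with $C$ depending only on $\alpha$. For an integer $j\ge0$, $\nrm{\cdot}_j$ is the norm of $C^{j+\eta}(\bbT^2)$. Given $\nu\le1$, set
\[
\nrm{\psi}_*=\nrm{\psi}_0+\nu^{1/2}\nrm{\psi}_1+\nu\nrm{\psi}_2 .
\]
Let $P_\Lambda$ be a smooth Fourier cutoff, equal to $1$ for $|k|\le\Lambda$ and to $0$ for $|k|\ge2\Lambda$. The operators $\calT$, $P_\Lambda$ and $e^{\nu t\Delta}$ are uniformly bounded in each norm $\nrm{\cdot}_j$. For $0<t\le1$ we have
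\begin{gather}
\nrm{e^{\nu t\Delta}\phi}_{j+1}\lesssim\frac{\nrm{\phi}_j}{(\nu t)^{1/2}},\qquad
\nrm{\nu\Delta e^{\nu t\Delta}\phi}_j\lesssim\frac{\nrm{\phi}_j}{t},\qquad
\nrm{e^{\nu t\Delta}(1-P_\Lambda)\phi}_j\lesssim\frac{\nrm{\phi}_j}{\nu t\Lambda^2},\label{heat}\\
\Big\Vert\int_0^te^{\nu(t-t')\Delta}G(t')\,dt'\Big\Vert_*\lesssim\sup_{t'}\nrm{G(t')}_0 .\label{maxreg}
\end{gather}
These follow from the Littlewood-Paley description of H\"older spaces, since $e^{\nu t\Delta}$ contracts the dyadic block of frequency $2^l$ by $Ce^{-c\nu t4^l}$; see \cite[Chapter 2]{BCD}. Finally, if $\rd_t\phi+v\cdot\nb\phi-\nu\Delta\phi=F$, the representation of $\phi$ by the stochastic flow gives, uniformly in $\nu$,
\begin{equation}\label{transport}
\nrm{\phi(t)}_0\le e^{\int_0^t\nrm{\nb v}_{L^\infty}}\Big(\nrm{\phi(0)}_0+\int_0^t\nrm{F}_0\Big).
\end{equation}

\subsubsection{Parameters}

The free parameters are a large integer $N_1$ and integers $0=q_0<q_1<q_2<\cdots$ with $q_n\ge q_{n-1}+3$. Set $N_{-1}=N_0=1$, and for $q\ge1$ and $n\ge1$,
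\begin{equation}\label{param}
N_{q+1}=\begin{cases}\lceil N_q^{1+100\eta}\rceil&\text{if }q\in\{q_1,q_2,\dots\},\\ \lceil N_q^{1+\eta}\rceil&\text{otherwise,}\end{cases}
\qquad\nu_n=N_{q_n}^{-2+\eta/2},\qquad\mu_n=\nu_n^{-\eta}.
\end{equation}
Note that $N_{q_n}^{19\eta/10}\le\mu_n\le N_{q_n}^{2\eta}$.
\begin{itemize}
\item Since $N_q\ge N_1^{(1+\eta)^{q-1}}$, we can fix $N_1$ so that
\begin{equation}\label{N1}
N_q^\eta\ge A\cdot100^q\quad\text{for all }q\ge1,
\end{equation}
where $A$ is a sufficiently large constant depending only on $\alpha$.
\item The $q_n$ are chosen inductively. The letter $K$ denotes constants which may depend on $\alpha,N_1,q_1,\dots,q_{n-1}$, but not on $q_n$ or on later choices. We take $q_n$ so large that $\nu_n\le\nu_{n-1}^4$ (for $n\ge2$), and that the finitely many inequalities of the form $K\le\mu_n^c$, $c>0$, used below hold.
\item When $n$ is fixed we write $\nu=\nu_n$ and $\mu=\mu_n$, and $\nrm{\cdot}_*$ refers to this $\nu$.
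\end{itemize}

\section{Proofs}

We define a stream function $\Phi$ which is a sum of smooth pieces with disjoint compact supports in time, and is zero elsewhere. The force is then given on each piece by
\begin{equation}\label{force}
G=\rd_t\Phi+\calQ(\Phi),\qquad g=\nb^\perp G .
\end{equation}
Thus $B=\nb^\perp\Phi$ solves the Euler equations with force $g$. We describe the construction on $[0,1]$ and repeat it with period $1$.

\subsection{Setup for the shear flows}\label{sec:shear}

The interval $[0,\delta]$ is the \emph{block} of level $1$. The middle third of a block of level $q$ is a \emph{gap} of level $q$, and its outer thirds are blocks of level $q+1$. There are $2^{q-1}$ gaps of level $q$, each of length $\delta3^{-q}$. Put
\[
M_q=\lceil N_q^{5\eta}\rceil,\qquad\tau_q=N_q^{-6\eta},\qquad d_q=N_q^\eta/N_{q-2}.
\]
At the left end of each gap of level $q$ we place $M_q$ consecutive intervals of length $\tau_q$, called \emph{units} of level $q$. They fit, since $M_q\tau_q\le2N_q^{-\eta}\le\delta3^{-q}$ by \eqref{N1}. The number of units of level at most $q_n$ is bounded by
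\begin{equation}\label{count}
2^{q_n}M_{q_n}\le N_{q_n}^{6\eta}\le\mu_n^4 .
\end{equation}

Let $i(q)\in\{1,2\}$ have the parity of $q$. Fix $\beta\in C_c^\infty(0,\frac12)$ with $\beta\ge0$ and $\int\beta=1$. In the first half of a unit $[t_0,t_0+\tau_q]$ we put the \emph{pulse}
\[
\Phi=b(t)N_q^{-1}\cos(N_qx_{i(q+1)}),\qquad b(t)=\frac{d_q}{M_q\tau_q}\,\beta\Big(\frac{t-t_0}{\tau_q}\Big).
\]
This is a shear in the direction $e_{i(q)}$, so $\calQ(\Phi)=0$. Over a whole gap, $\int b\,dt=d_q$. On each pulse, for $j\le3$,
\begin{equation}\label{pulse}
\nrm{B}_{L^\infty}\lesssim d_qN_q^\eta,\qquad\int\nrm{B}_j\,dt\lesssim d_qN_q^{j-4\eta},\qquad\nrm{G}_0\lesssim d_qN_q^{-1+8\eta},\qquad\nrm{g}_{C^\alpha_{t,x}}\lesssim d_qN_q^{\alpha+7\eta}.
\end{equation}
From \eqref{param} we also have
\begin{equation}\label{dq}
d_q\lesssim N_q^{-1+201\eta}\quad(q\ge3),\qquad d_q\lesssim N_q^{-1+3\eta}\quad(q_{n-1}+2<q\le q_n).
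\end{equation}

\subsection{Setup for the small-scale waves}\label{sec:wave}

In the second half of a unit of level $q$, we place one interval of length $T_n=\mu_n^{-10}$ for each $n$ with $q_n\ge q$. We call it an \emph{$n$-slot}. The slots are consecutive, start at the midpoint of the unit, and appear in increasing order of $n$. They fit, since $T_n\le N_{q_n}^{-19\eta}$ and $T_{n+1}\le T_n/2$.

To each $n$-slot $I$ we attach a \emph{control} $\zeta_I$ in the set
\[
\calB_n=\Big\{\zeta:\bbT^2\to\bbR\ :\ \int\zeta\,dx=0,\ \nrm{\zeta}_*\le\mu_n\nu_n\Big\}.
\]
The controls are arbitrary until Lemma \ref{lem:fixed}, and all estimates are uniform in them.

Fix an $n$-slot with control $\zeta$, and translate it to $[0,T]$. The parameters are
\[
T=\mu^{-10},\qquad s=\mu^{-14},\qquad\Lambda=\mu^7\nu^{-1/2},\qquad\rho=\mu^{19}\nu,\qquad\kappa=\lceil\mu^{50}\nu^{-1/2}\rceil .
\]
Since $\kappa\le\nu^{-1}$, we have $\kappa^\eta\le\mu$. Let $\xi_1=(1,0)$ and $\xi_2=(1,1)$, and define
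\[
Q_ir=\calT(r\,\xi_i^\perp\otimes\xi_i^\perp)=\Delta^{-1}(\xi_i\cdot\nb)(\xi_i^\perp\cdot\nb)r .
\]
Then $Q_1=\Delta^{-1}\rd_1\rd_2$ and $Q_2=\Delta^{-1}(\rd_2^2-\rd_1^2)$, so $4Q_1^2+Q_2^2$ is the identity on mean-zero functions. Hence $r_1=-4Q_1P_\Lambda\zeta$ and $r_2=-Q_2P_\Lambda\zeta$ satisfy
\begin{equation}\label{ri}
Q_1r_1+Q_2r_2=-P_\Lambda\zeta,\qquad\nrm{r_i}_*\lesssim\mu\nu .
\end{equation}
Fix $\chi\in C_c^\infty(0,1)$ with $\int\chi=0$ and $\int\chi^2=1$. The \emph{wave} in the slot is
\[
\Phi=\chi_1(t)\phi_1+\chi_2(t)\phi_2,\qquad\chi_i(t)=s^{-1/2}\chi(t/s-i+1),
\]
where
\[
\phi_i=\kappa^{-1}a_i\sin(\kappa\,\xi_i\cdot x),\qquad a_i=\sqrt{2\rho}\,\Big(1+\frac{r_i}{2\rho}\Big).
\]
The two terms have disjoint supports in $[0,2s]$. Each is a fixed stream function multiplied by a function of time with zero integral. Therefore \emph{the flow map of a wave across its slot is the identity}.

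\begin{lemma}\label{lem:wave}
In an $n$-slot, $G=\sum_i\chi_i^2\,Q_ir_i+G'$ with $\nrm{G'}_0\lesssim\mu^{-3}\nu$. Moreover
\begin{equation}\label{wavebounds}
\nrm{B}_{L^\infty}\lesssim\mu^{17}\nu^{1/2},\qquad\nrm{G}_0\lesssim\mu^{15}\nu,\qquad\nrm{g}_{C^\alpha_{t,x}}\lesssim\mu^{115}\nu^{(1-\alpha)/2}.
\end{equation}
\end{lemma}

\begin{proof}
We have $G=\sum_i(\chi_i'\phi_i+\chi_i^2\calQ(\phi_i))$, and we drop the index $i$. The function $a$ has frequencies at most $2\Lambda$, with $|a|\lesssim\rho^{1/2}$ and $|\nb a|\lesssim\Lambda\rho^{1/2}$. Thus $\nrm{\phi}_0\lesssim\rho^{1/2}\kappa^{\eta-1}$ and $|B|\lesssim(\rho/s)^{1/2}\le\mu^{17}\nu^{1/2}$. Next,
\[
\nb^\perp\phi\otimes\nb^\perp\phi=\Big(\rho+r+\frac{r^2}{4\rho}\Big)\xi^\perp\otimes\xi^\perp+\frac{a^2}2\cos(2\kappa\,\xi\cdot x)\,\xi^\perp\otimes\xi^\perp+R,
\]
where $R$ has frequencies $\lesssim\kappa$ and $|R|\lesssim\rho\Lambda/\kappa$. By Bernstein's inequality, $\nrm{\calT R}_0\lesssim\rho\Lambda\kappa^{\eta-1}$. The image under $\calT$ of the middle term is
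\[
\tfrac12\Delta^{-1}(\xi\cdot\nb)\big[\cos(2\kappa\,\xi\cdot x)\,\xi^\perp\cdot\nb(a^2)\big].
\]
Its frequencies are comparable to $\kappa$, so it obeys the same bound. Also $Q\rho=0$ and $\nrm{r^2/\rho}_0\lesssim\mu^2\nu^2/\rho$. Altogether,
\[
\nrm{G'}_0\lesssim s^{-3/2}\rho^{1/2}\kappa^{\eta-1}+s^{-1}\rho\Lambda\kappa^{\eta-1}+s^{-1}\mu^2\nu^2/\rho\lesssim(\mu^{-18}+\mu^{-9}+\mu^{-3})\nu .
\]
With \eqref{ri}, this gives $\nrm{G}_0\lesssim s^{-1}\mu\nu=\mu^{15}\nu$. A space derivative of $G$ costs a factor $\kappa$, and a time derivative costs $s^{-1}\le\kappa$. Hence $\nrm{g}_{C^\alpha_{t,x}}\lesssim\kappa^{1+\alpha}\mu^{15}\nu$, which implies the last bound.
\end{proof}

Since $1-\alpha=1000\eta$, the bounds \eqref{pulse}, \eqref{dq} and \eqref{wavebounds} show that the $C^\alpha_{t,x}$ norms of the pieces of $g$ are uniformly bounded. The pieces have disjoint supports in time, and each vanishes at the ends of its interval. So $g\in C^\alpha(\bbR\times\bbT^2)$, with a bound independent of the controls. In particular, \eqref{planar} is globally well-posed, and its solutions are classical after the initial time.

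\subsection{Inviscid limits}\label{sec:inviscid}

Fix $n$. There are finitely many $n$-slots in each period. The time from the start of one $n$-slot to the start of the next has length at most $1$, and consists of three intervals in the following order.
\begin{itemize}
\item The \emph{$n$-slot} itself.
\item A \emph{quiet interval}, which ends at the start of the next unit of level at most $q_n$. It contains only pulses of level $q>q_n$ and $m$-slots with $m>n$.
\item An \emph{active interval}, from the start of that unit to the start of its $n$-slot. It contains one pulse, and possibly $m$-slots with $m<n$.
\end{itemize}
Let $\bar B_n$ be equal to $B$ on the active intervals and to zero elsewhere. In the next four lemmas, $\psi$ solves \eqref{stream} with $\nu=\nu_n$.

\subsubsection{Slots and quiet intervals}

\begin{lemma}\label{lem:small}
Let $T\le1$. Let $z$ solve $\rd_tz=\nu\Delta z+G$ on $[0,T]$ with $z(0)=\psi(0)$, and put $Z=\sup_t\nrm{z}_*$. There is $c=c(\alpha)>0$ such that, if $Z\le c\nu T^{-1/2}$, then $\sup_t\nrm{\psi-z}_*\lesssim T^{1/2}Z^2/\nu$.
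\end{lemma}

\begin{proof}
The product rule gives $\nrm{\calQ(\psi)}_0+\nu^{1/2}\nrm{\calQ(\psi)}_1\lesssim\nu^{-1}\nrm{\psi}_*^2$. By the first estimate in \eqref{heat},
\[
\Big\Vert\int_0^te^{\nu(t-t')\Delta}\calQ(\psi)\,dt'\Big\Vert_*\lesssim T^{1/2}\nu^{-1}\sup_t\nrm{\psi}_*^2 .
\]
The same holds for the associated bilinear form. Picard iteration produces a solution with $\sup_t\nrm{\psi}_*\le2Z$, and the claim follows by uniqueness.
\end{proof}

The next lemma shows that the wave removes the error, provided that its control equals the incoming state.

\begin{lemma}\label{lem:slot}
Suppose that $\psi=\zeta_I$ at the start of an $n$-slot $I$. Then $\nrm{\psi}_*\lesssim\mu\nu$ on $I$, and $\nrm{\psi}_*\lesssim\mu^{-3}\nu$ at the end of $I$.
\end{lemma}

\begin{proof}
Take $I=[0,T]$ and $\zeta=\zeta_I$. By Lemma \ref{lem:wave} and \eqref{maxreg}, the linear solution is $z=z_1+z_2$, where $\nrm{z_2}_*\lesssim\mu^{-3}\nu$ and
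\[
z_1(t)=e^{\nu t\Delta}\zeta+\sum_i\int_0^t\chi_i(t')^2e^{\nu(t-t')\Delta}Q_ir_i\,dt' .
\]
Since $\int\chi_i^2=1$, it follows from \eqref{ri} that $Z\lesssim\mu\nu$, and that
\[
z_1(T)=e^{\nu T\Delta}(1-P_\Lambda)\zeta+\sum_i\int_0^{2s}\chi_i(t')^2\big(e^{\nu(T-t')\Delta}-e^{\nu T\Delta}\big)Q_ir_i\,dt' .
\]
The last two estimates in \eqref{heat} give
\[
\nrm{z_1(T)}_*\lesssim\big((\nu T\Lambda^2)^{-1}+s/T\big)\mu\nu=2\mu^{-3}\nu .
\]
Finally, Lemma \ref{lem:small} applies because $T^{-1/2}=\mu^5$. It yields $\nrm{\psi-z}_*\lesssim\mu^{-5}\mu^2\nu=\mu^{-3}\nu$.
\end{proof}

\begin{lemma}\label{lem:quiet}
If $\nrm{\psi}_*\lesssim\mu^{-3}\nu$ at the start of a quiet interval, then $\nrm{\psi}_*\lesssim\mu^{-3}\nu$ throughout it.
\end{lemma}

\begin{proof}
In an $m$-slot with $m>n$, \eqref{wavebounds} gives $\nrm{G}_0\lesssim\nu_m^{1/2}\le\nu^2$. For a pulse of level $q>q_n$, we have $N_q\ge N_{q_n}^{1+100\eta}$ and $N_{q-2}\ge N_{q_n-1}\gtrsim N_{q_n}^{1-\eta}$. So by \eqref{pulse},
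\[
\nrm{G}_0\lesssim N_q^{-1+9\eta}N_{q-2}^{-1}\lesssim N_{q_n}^{-2-89\eta}\le\mu^{-3}\nu .
\]
By \eqref{maxreg}, the linear solution has $Z\lesssim\mu^{-3}\nu$. Now apply Lemma \ref{lem:small}.
\end{proof}

\subsubsection{Active intervals}

On every active interval,
\begin{equation}\label{B}
\int\nrm{B}_1\,dt\le K,\qquad\int\big(\nu^{1/2}\nrm{B}_2+\nu\nrm{B}_3\big)\,dt\le K\mu^{-1/4}.
\end{equation}
To see this, let $q$ be the level of the unit. If $q\le q_{n-1}+2$, then $\nrm{B}_3\le K$, because the waves are trigonometric polynomials of degree at most $K$ with coefficients at most $K$. If $q_{n-1}+2<q\le q_n$, the interval contains no waves. Then \eqref{pulse} and \eqref{dq} give $\int\nrm{B}_j\,dt\lesssim N_q^{j-1-\eta}$, and we use
\[
\nu^{1/2}N_q^{1-\eta}+\nu N_q^{2-\eta}\le2N_{q_n}^{-\eta/2}\le2\mu^{-1/4}.
\]

\begin{lemma}\label{lem:active}
If $\nrm{\psi}_*\lesssim\mu^{-3}\nu$ at the start of an active interval, then throughout it
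\[
\nrm{\nb^\perp\psi-B}_{L^\infty}\le K\mu^{-1/4}\nu^{1/2},\qquad\nrm{\psi-\Phi}_*\le K\nu .
\]
In particular, $\psi\in\calB_n$ at the end of the interval.
\end{lemma}

\begin{proof}
Put $\varphi=\psi-\Phi$, $w=\nb^\perp\varphi$, $\omega=\Delta\varphi$ and $v=B+w$. Recall that $\Phi=0$ at both ends of the interval.

\medskip
\noindent\textit{Step 1. Velocity and vorticity.} By \eqref{force},
\begin{align*}
\rd_tw+v\cdot\nb w-\nu\Delta w&=-w\cdot\nb B-\nb\pi+\nu\Delta B,\\
\rd_t\omega+v\cdot\nb\omega-\nu\Delta\omega&=-w\cdot\nb\curl B+\nu\Delta\curl B .
\end{align*}
Since $\dv(v\cdot\nb w)=\dv(w\cdot\nb v)$, the pressure solves $-\Delta\pi=\dv(w\cdot\nb(v+B))$. Hence $\nrm{\nb\pi}_0\lesssim(\nrm{B}_1+\nrm{\omega}_0)\nrm{w}_0$.

Let $Y=\nu^{1/2}\nrm{w}_0+\nu\nrm{\omega}_0$, which is initially $\lesssim\mu^{-3}\nu$. As long as $Y\le\nu$, we have $\nrm{\omega}_0\le1$ and thus $\int\nrm{\nb v}_{L^\infty}dt\le K$. Then \eqref{transport} and \eqref{B} give
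\[
Y(t)\le K\mu^{-1/4}\nu+K\int^t\big(1+\nrm{B}_1+\nu^{1/2}\nrm{B}_2\big)Y\,dt' .
\]
By Gronwall's inequality, $Y\le K\mu^{-1/4}\nu<\nu$. By continuity this holds on the whole interval, which proves the first claim.

\medskip
\noindent\textit{Step 2. Stream function.} Write
\[
B_iw_j+w_iB_j=\rd_j^\perp(B_i\varphi)+\rd_i^\perp(B_j\varphi)-\varphi\Sigma_{ij},\qquad\Sigma_{ij}=\rd_j^\perp B_i+\rd_i^\perp B_j .
\]
The operator $\Delta^{-1}\rd_i^\perp\rd_j$ annihilates the first term and maps the second to $B\cdot\nb\varphi$. Therefore
\[
\rd_t\varphi+B\cdot\nb\varphi-\nu\Delta\varphi=\calT(\varphi\Sigma)-\calQ(\varphi)+\nu\Delta\Phi .
\]
The right side has $\nrm{\cdot}_0$ norm $\lesssim\nrm{B}_1(\nrm{\varphi}_0+\nu)+\nrm{w}_0^2$, and $\nrm{w}_0^2\le\nu$ by Step 1. So \eqref{transport}, \eqref{B} and Gronwall's inequality give $\nrm{\varphi}_0\le K\nu$. Hence $\nrm{\varphi}_*\lesssim\nrm{\varphi}_0+Y\le K\nu$. The last claim follows by taking $\mu\ge K$.
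\end{proof}

\subsubsection{Choice of the controls}

\begin{lemma}\label{lem:fixed}
The controls can be chosen so that, for every $n$, \eqref{planar} with $\nu=\nu_n$ has a classical solution $v_n$ of period $1$ satisfying
\begin{equation}\label{close}
\sup_t\nrm{v_n-\bar B_n}_{L^\infty}\lesssim\mu_n\nu_n^{1/2},\qquad\int_l^{l+1}\nrm{v_n-\bar B_n}_{L^\infty}^2\,dt\le\mu_n^{-1/4}\nu_n\quad(l\in\mathbb Z).
\end{equation}
If the controls are allowed to differ from one period to the next, they can be chosen so that \eqref{close} holds on $t\ge0$ for the solutions with $v_n(0)=0$.
\end{lemma}

\begin{proof}
Let $X$ be the product of the sets $\calB_n$ over all $n$ and all $n$-slots in one period. Each factor is convex and compact in $H^1(\bbT^2)$, so $X$ is convex and compact in the product topology.

Given $\zeta=(\zeta_I)\in X$, let $g$ be the corresponding force. For an $n$-slot $I$, let $I^-$ be the preceding $n$-slot. Solve \eqref{stream} with $\nu=\nu_n$, starting from $\zeta_{I^-}$ at the start of $I^-$. Let $F(\zeta)_I$ be the value of this solution at the start of $I$. Lemmas \ref{lem:slot}, \ref{lem:quiet} and \ref{lem:active}, applied in this order, show that $F(\zeta)_I\in\calB_n$. Thus $F$ maps $X$ into $X$.

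Suppose that a sequence of controls converges in $X$. Each wave depends on finitely many Fourier coefficients of one control, and the forces are uniformly bounded. So the forces converge in $L^2_{t,x}$. Solutions of the 2D Navier-Stokes equations depend continuously in $L^2$ on the initial velocity and the force. Hence $F$ is continuous, and it has a fixed point by the Schauder-Tychonoff theorem.

At a fixed point, the solutions between consecutive $n$-slots join to form a periodic solution $v_n$, for every $n$. By the three lemmas, $\nrm{v_n-\bar B_n}_{L^\infty}$ is at most $K\mu^{-1/4}\nu^{1/2}$ outside the $n$-slots, and is $\lesssim\mu\nu^{1/2}$ inside them. By \eqref{count}, the $n$-slots in one period have total length at most $\mu^{-6}$. So the integral in \eqref{close} is at most $K\mu^{-1/2}\nu$, and \eqref{close} follows.

For the last statement, let $X$ be the product over all slots in $[0,\infty)$. For the first $n$-slot $I$, define $F(\zeta)_I$ using the solution which starts from zero at $t=0$. This solution passes through part of a quiet interval and then one active interval, so the argument is unchanged.
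\end{proof}

\subsection{Dissipation of the vertical velocity}\label{sec:scalar}

Fix $n$. We first study the equation with drift $\bar B_n$,
\begin{equation}\label{ref}
\rd_t\theta+\bar B_n\cdot\nb\theta=\nu\Delta\theta .
\end{equation}
All operator norms below are taken on $L^2(\bbT^2)$, where the solution operators are contractions. We identify a Fourier multiplier with its symbol. Put $\epsilon_q=C_0N_q^{-\eta/4}$, where $C_0$ is a large absolute constant. Let $\Pi_q$ be the projection onto the frequencies
\[
|k_{i(q+1)}|<N_q/2,\qquad|k_{i(q)}|<N_{q+1}/2 .
\]

\subsubsection{One gap}

\begin{lemma}\label{lem:gap}
For $1\le q\le q_n$ there is a multiplier $j_q$ with $|j_q|\le1$ and
\begin{equation}\label{jq}
|j_q(k)|\le\epsilon_q\qquad\text{whenever }|k_{i(q)}|\ge N_{q-2}/2,
\end{equation}
such that the solution operator $S$ of \eqref{ref} across any gap of level $q$ satisfies $\nrm{\Pi_qS\Pi_q-j_q\Pi_q}\le\epsilon_q$.
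\end{lemma}

\begin{proof}
By symmetry assume $i(q)=1$, and translate the gap to $[0,L]$. Let $S'$ be the solution operator with the waves removed, that is, with drift $b(t)\sin(N_qx_2)e_1$. Define $j_q(k)=\int e^{-ik\cdot x}S'e^{ik\cdot x}\,dx$. The operator $S'$ preserves $k_1$ and changes $k_2$ only by multiples of $N_q$. So $\Pi_qS'\Pi_q=j_q\Pi_q$.

Let $W=(W^1,W^2)$ be a Brownian motion with generator $\nu\Delta$. Then
\[
S'e^{ik\cdot x}=\mathbb E\exp\Big(ik\cdot(x+W_L)-ik_1\int_0^Lb(L-t)\sin\big(N_q(x_2+W^2_t)\big)\,dt\Big).
\]
Multiplying by $e^{-ik\cdot x}$ and averaging in $x_2$, we find
\[
|j_q(k)|\le\mathbb E\,\big|J_0(|k_1||Z|)\big|,\qquad Z=\int_0^Lb(L-t)e^{iN_qW_t^2}\,dt,
\]
where the Bessel function satisfies $|J_0(r)|\le\min(1,Cr^{-1/2})$. The function $b$ is non-negative, has integral $d_q$, and is supported in an interval of length at most $2N_q^{-\eta}$. Since $\nu\le N_q^{-2+\eta/2}$,
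\[
\mathbb E\,\big||Z|-d_q\big|\le d_qN_q(4\nu N_q^{-\eta})^{1/2}\le2d_qN_q^{-\eta/4}.
\]
Thus $|Z|\ge d_q/2$ outside an event of probability at most $4N_q^{-\eta/4}$. If $|k_1|\ge N_{q-2}/2$, then $|k_1|d_q\ge N_q^\eta/2$, and \eqref{jq} follows.

If $q>q_{n-1}$, then $\bar B_n$ contains no waves in the gap, so $S=S'$. Suppose that $q\le q_{n-1}$. Then both drifts are bounded by $K$ in $C^1$, and the frequencies in $\Pi_q$ are at most $K$. For either drift, the viscous solution $\theta$ and the inviscid solution $\theta^0$ with the same datum satisfy
\[
\nrm{\theta(L)-\theta^0(L)}_{L^2}^2\le\frac\nu2\int_0^L\nrm{\nb\theta^0}_{L^2}^2\,dt .
\]
The two inviscid solution operators across the gap coincide, because the flow map of each wave is the identity. Hence $\nrm{(S-S')\Pi_q}\le K\nu^{1/2}\le\epsilon_q$.
\end{proof}

\subsubsection{One block}

\begin{lemma}\label{lem:block}
The solution operator of \eqref{ref} across a block of level $1$ has norm at most $\delta/2$ on mean-zero functions.
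\end{lemma}

\begin{proof}
On a block of level $q_n+1$ we have $\bar B_n=0$. So the solution operator there is the multiplier
\[
m_{q_n+1}(k)=\exp(-\nu\delta3^{-q_n}|k|^2).
\]
By \eqref{N1} we have $3^{q_n}\le N_{q_n}^{\eta/4}$. Hence $m_{q_n+1}(k)\le\epsilon_{q_n}$ for $|k|\ge N_{q_n}/2$. For $q\le q_n$ define $m_q=m_{q+1}^2j_q$, so that $|m_q|\le1$. We claim that
\begin{equation}\label{filter}
\nrm{m_{q+1}(1-\Pi_q)}\le\epsilon_q .
\end{equation}
There are two cases.
\begin{itemize}
\item If $|k_{i(q+1)}|\ge N_q/2$, use \eqref{jq} for the factor $j_{q+1}$ when $q<q_n$, and use the factor $m_{q_n+1}$ when $q=q_n$.
\item If $|k_{i(q)}|\ge N_{q+1}/2$, use \eqref{jq} for the factor $j_{q+2}$ when $q+2\le q_n$, and use the factor $m_{q_n+1}$ otherwise.
\end{itemize}
Combining \eqref{filter} with Lemma \ref{lem:gap}, we get
\[
\nrm{m_{q+1}Sm_{q+1}-m_q}\le4\epsilon_q
\]
for every gap of level $q$.

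Let $E_q$ be the supremum, over blocks of level $q$, of the distance from the solution operator to $m_q$. Such a block consists of a block of level $q+1$, a gap, and another block of level $q+1$. Therefore $E_q\le2E_{q+1}+4\epsilon_q$, and $E_{q_n+1}=0$. Since $N_{-1}=N_0=1$, \eqref{jq} also gives $|m_1(k)|\le|j_1(k)j_2(k)|\le\epsilon_1$ for every $k\ne0$. The norm in question is thus at most
\[
\epsilon_1+\sum_{q\ge1}2^{q+1}\epsilon_q\lesssim A^{-1/4}\sum_{q\ge1}2^q\,100^{-q/4}.
\]
This is at most $\delta/2$ if the constant $A$ in \eqref{N1} is large.
\end{proof}

\subsubsection{Final estimates and proofs of Theorems \ref{thm:planar} and \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:planar}]
Take either choice of controls from Lemma \ref{lem:fixed}. The field $B-\bar B_n$ consists of the pulses of level $q>q_n$ and the waves in $m$-slots with $m\ge n$. By \eqref{pulse}, \eqref{dq} and \eqref{wavebounds}, $B$ is bounded and $\bar B_n\to B$ uniformly. By \eqref{close}, $v_n\to B$ uniformly. Each piece of $B$ is a smooth forced Euler flow which starts and ends at rest, so $g$ does no net work on it. This proves the first assertion.

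Let $\theta$ and $\bar\theta$ be the solutions with drifts $v_n$ and $\bar B_n$ and the same mean-zero datum at time $l$. Their difference solves the equation with drift $v_n$ and source $-(v_n-\bar B_n)\cdot\nb\bar\theta$. The energy identity for $\bar\theta$ gives $2\nu\int\nrm{\nb\bar\theta}_{L^2}^2\,dt\le\nrm{\theta(l)}_{L^2}^2$. So by the Cauchy-Schwarz inequality and \eqref{close},
\[
\nrm{(\theta-\bar\theta)(l+\delta)}_{L^2}\le\int_l^{l+\delta}\nrm{v_n-\bar B_n}_{L^\infty}\nrm{\nb\bar\theta}_{L^2}\,dt\le\mu_n^{-1/8}\nrm{\theta(l)}_{L^2}.
\]
We may assume $\mu_n^{-1/8}\le\delta/2$. Then Lemma \ref{lem:block} gives \eqref{contraction}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $v_n$ from Theorem \ref{thm:planar}. Its first assertion shows that $v_n$ is uniformly bounded and that $\brk{g\cdot v_n}\to0$. Since \eqref{scalar} is linear, we may assume $\nrm{h}_{L^2}=1$.

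\medskip
\noindent\textit{Step 1. The energy.} By \eqref{contraction} and Duhamel's formula, a mean-zero solution of \eqref{scalar} with $v=v_n$ and $\nu=\nu_n$ satisfies
\[
\nrm{\theta(l+\delta)}_{L^2}\le\delta\nrm{\theta(l)}_{L^2}+\delta,\qquad\nrm{\theta(l+1)}_{L^2}\le\delta\nrm{\theta(l)}_{L^2}+1 .
\]
In the periodic case, the time-one map is an affine contraction on mean-zero functions, and we let $\theta_n$ be the periodic solution given by its fixed point. In the other case we take $\theta_n(0)=0$. In both cases $\nrm{\theta_n(l)}_{L^2}\le(1-\delta)^{-1}$ for all $l$. Consequently
\[
\nrm{\theta_n(l+\delta)}_{L^2}\le3\delta,\qquad\sup_t\nrm{\theta_n(t)}_{L^2}\le2 .
\]
Then $u_n=(v_n,\theta_n)$ solves \eqref{NS} and obeys the first bound in \eqref{main}.

\medskip
\noindent\textit{Step 2. The dissipation.} On $[l+\delta,l+1]$ we have $v_n\to0$ uniformly. So on this interval, uniformly in $t$ and $l$,
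\[
\frac d{dt}\int h\theta_n\,dx=1+\int\theta_n\,(v_n\cdot\nb h+\nu_n\Delta h)\,dx=1+o(1)\qquad\text{as }n\to\infty .
\]
Integrating twice and using Step 1, we obtain
\[
\int_l^{l+1}\!\!\int h\theta_n\,dx\,dt\ge\tfrac12(1-\delta)^2-3\delta-2\delta-o(1)\ge\tfrac13
\]
for all large $n$ and all $l$. Since $\theta_n$ is bounded in $L^2$, the energy identity for \eqref{scalar} gives
\[
\nu_n\brk{|\nb u_n|^2}\ge\nu_n\brk{|\nb\theta_n|^2}=\brk{h\theta_n}\ge\tfrac13 .
\]
This is the second bound in \eqref{main}. The uniqueness of the solutions starting from rest is the usual weak-strong uniqueness.
\end{proof}

\section{Conclusion}

We placed shear flows in the gaps of a Cantor set of times, and followed each of them by waves which cancel the viscous error at one viscosity while leaving the fluid essentially undisturbed at the others. The resulting H\"older force does not depend on the viscosity. Along a sequence of vanishing viscosities, it makes the 3D Navier-Stokes flow dissipate the energy supplied by any steady, smooth, mean-zero vertical force $h(x_1,x_2)e_3$ at a fixed mean rate, with bounded energy for all time.

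\begin{thebibliography}{99}
\bibitem{AS} A. Agrachev and A. Sarychev, \emph{Controllability of 2D Euler and Navier-Stokes equations by degenerate forcing}, Comm. Math. Phys. 265 (2006).
\bibitem{AV} S. Armstrong and V. Vicol, \emph{Anomalous diffusion by fractal homogenization}, Ann. PDE 11 (2025).
\bibitem{BCD} H. Bahouri, J.-Y. Chemin and R. Danchin, \emph{Fourier analysis and nonlinear partial differential equations}, Springer, 2011.
\bibitem{BCCDS} E. Bru\`e, M. Colombo, G. Crippa, C. De Lellis and M. Sorella, \emph{Onsager critical solutions of the forced Navier-Stokes equations}, Commun. Pure Appl. Anal. 23 (2024).
\bibitem{BD} E. Bru\`e and C. De Lellis, \emph{Anomalous dissipation for the forced 3D Navier-Stokes equations}, Comm. Math. Phys. 400 (2023).
\bibitem{C} A. Cheskidov, \emph{Dissipation anomaly and anomalous dissipation in incompressible fluid flows}, arXiv:2311.04182.
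\bibitem{CP} A. Cheskidov and Q. Peng, \emph{Anomalous dissipation at Onsager-critical regularity}, arXiv:2512.24568.
\bibitem{CCS} M. Colombo, G. Crippa and M. Sorella, \emph{Anomalous dissipation and lack of selection in the Obukhov-Corrsin theory of scalar turbulence}, Ann. PDE 9 (2023).
\bibitem{DS} C. De Lellis and L. Sz\'ekelyhidi Jr., \emph{Dissipative continuous Euler flows}, Invent. Math. 193 (2013).
\bibitem{DF} C. R. Doering and C. Foias, \emph{Energy dissipation in body-forced turbulence}, J. Fluid Mech. 467 (2002).
\bibitem{DEIJ} T. D. Drivas, T. M. Elgindi, G. Iyer and I.-J. Jeong, \emph{Anomalous dissipation in passive scalar transport}, Arch. Ration. Mech. Anal. 243 (2022).
\bibitem{DR} J. Duchon and R. Robert, \emph{Inertial energy dissipation for weak solutions of incompressible Euler and Navier-Stokes equations}, Nonlinearity 13 (2000).
\bibitem{EL} T. M. Elgindi and K. Liss, \emph{Norm growth, non-uniqueness, and anomalous dissipation in passive scalars}, arXiv:2309.08576.
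\bibitem{HR} E. Hess-Childs and K. Rowan, \emph{A universal total anomalous dissipator}, arXiv:2501.18526.
\bibitem{JY} I.-J. Jeong and T. Yoneda, \emph{Vortex stretching and enhanced dissipation for the incompressible 3D Navier-Stokes equations}, arXiv:2001.02333.
\bibitem{JS} C. J. P. Johansson and M. Sorella, \emph{Anomalous dissipation via spontaneous stochasticity with a two-dimensional autonomous velocity field}, preprint, 2024.
\bibitem{K41} A. N. Kolmogorov, \emph{Dissipation of energy in the locally isotropic turbulence}, Dokl. Akad. Nauk SSSR 32 (1941).
\bibitem{L} C. Li, \emph{An annular spiral construction for anomalous dissipation in the forced Navier-Stokes equations}, arXiv:2611.29458.
\bibitem{S} A. Shnirelman, \emph{On the nonuniqueness of weak solution of the Euler equation}, Comm. Pure Appl. Math. 50 (1997).
\end{thebibliography}

\end{document}
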